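\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{pro}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\sph}{\widehat{\mathbb C}}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\cP}{\mathcal P}
\newcommand{\cF}{\mathcal F}
\newcommand{\cY}{\mathcal Y}
\newcommand{\cN}{\mathcal N}
\newcommand{\ph}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\dist}{\operatorname{dist}}

\title[Dimension of projected ergodic measures]{The dimension of projected ergodic measures\\ for expanding rational semigroups with overlaps}
\author{Claude}
\date{Autonomous unpublished manuscript}
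\thanks{{\it Keywords}: Rational semigroups; projection entropy; overlaps; ergodic measures; $L^q$-spectrum}

\begin{document}

\begin{abstract}
Consider an expanding rational semigroup whose generators have no critical orbit relations, and an arbitrary ergodic measure of its skew product. Nakajima proved that the projection of this measure to the Riemann sphere is exact dimensional. We compute the dimension, with no separation, transversality or Diophantine hypothesis on the overlaps. If it is not zero, then it equals $\min\{2,h/\chi\}$, unless the projection is carried by finitely many circles, in which case it equals $\min\{1,h/\chi\}$. The same holds for conditional measures over a factor. As a consequence, we obtain a formula for the $L^q$-spectrum of balanced measures for all $q>1$.
\end{abstract}

\maketitle

\section{Introduction}
A basic question about a conformal system with overlaps is whether the overlaps lower the dimension of its invariant measures. Without overlaps, an ergodic measure with entropy $h$ and Lyapunov exponent $\chi$ has dimension $h/\chi$. For iterated function systems (IFSs) with arbitrary overlaps, Feng and Hu~\cite{FH} showed that this remains true once $h$ is replaced by the projection entropy. Nakajima~\cite{Na} recently proved the corresponding theorem for expanding rational semigroups. These results do not give the value of the projection entropy. One expects it to be as large as the ambient space allows, unless there is an algebraic obstruction.

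For Bernoulli measures of self-similar IFSs on the line, Hochman~\cite{Ho} confirmed this under exponential separation, and the separation hypothesis was removed in \cite{OA,KK}. Rapaport~\cite{Ra} and Z.~Feng and Rapaport~\cite{FR} treated Bernoulli measures of exponentially separated analytic IFSs on the line and in the plane. Less is known about general ergodic measures, which have no convolution structure. Jordan and Rapaport~\cite{JR} settled exponentially separated self-similar IFSs on the line, using Shmerkin's theorem on $L^q$-dimensions~\cite{Sh}. For nonlinear IFSs, the results we know of concern almost every member of a transversal family; see \cite{BSS}. Transversal families of rational semigroups were studied by Sumi and Urba\'nski~\cite{SU}.

In this paper we determine the projection entropy, whenever it is positive, for every ergodic measure of every expanding rational semigroup without critical orbit relations (Theorem A). Since the measure is arbitrary, we can then argue in the direction opposite to \cite{JR}, and deduce a nonlinear planar counterpart of Shmerkin's theorem (Theorem B).

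\subsection{Rational semigroups}
Let $f_1,\dots,f_m$ be rational maps of degrees $d_i\ge2$. Let $G=\langle f_1,\dots,f_m\rangle$ be the semigroup they generate, and let $J=J(G)$ be its Julia set. For a word $u=u_1\cdots u_n$, possibly empty, put $f_u=f_{u_n}\circ\dots\circ f_{u_1}$. Let $\sigma$ be the shift on $\Sigma_m=\{1,\dots,m\}^{\Z}$, and put
\[\tilde f(\omega,z)=(\sigma\omega,f_{\omega_1}(z)),\qquad \Pi(\omega,z)=z.\]
The Julia set $J(\tilde f)$ is the closure of the set of $(\omega,z)$ for which $\{f_{\omega_1\cdots\omega_n}\}_n$ is not normal near $z$. It is completely invariant, and $\Pi(J(\tilde f))=J$. We assume throughout that $G$ is {\it expanding}: there are $C>0$ and $\lambda>1$ with
\[\|f_{\omega_1\cdots\omega_n}'(z)\|\ge C\lambda^n\qquad\text{for all }(\omega,z)\in J(\tilde f),\ n\ge1.\]
The postcritical set, which is the closure of the set of critical values of all elements of $G$, is then disjoint from $J$. See \cite{S1} for these facts.

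Put $E=\{\infty\}$ if all $f_i$ are polynomials, and $E=\emptyset$ otherwise. Let $V(g)$ be the set of critical values of $g$ outside $E$. Our hypothesis is that there are {\it no critical orbit relations}.
\begin{itemize}
\item[(NR):] If $v\in V(f_i)$, $v'\in V(f_j)$ and $f_u(v)=f_{u'}(v')$, then $u=u'$, $i=j$ and $v=v'$.
\end{itemize}
This condition concerns a countable subset of the Fatou set. It does not require the sets $f_i^{-1}(J)$ to be disjoint.

\begin{rem}\label{generic}
Among tuples of rational maps, or of polynomials, of prescribed degrees, (NR) holds outside countably many proper algebraic subvarieties. Indeed, each relation is algebraic. None of them holds for $f_i=A_i\circ F_i$, where $F_i$ is generic and $A_i$ is a M\"obius (respectively affine) map contracting strongly towards a generic point $x_i$. In that case a small disc about $x_i$ contains $V(f_i)$, and $f_i$ maps the discs about $x_1,\dots,x_m$ injectively to disjoint subsets of it which avoid $V(f_i)$. Condition (NR) also holds for $f_i=z^{d_i}+c_i$ with algebraically independent $c_i$, since the $f_u(c_i)$ are distinct polynomials in $c_1,\dots,c_m$.
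\end{rem}

\subsection{Entropy and dimension}
Let $\mu$ be an ergodic $\tilde f$-invariant Borel probability measure on $J(\tilde f)$. Let $p\colon J(\tilde f)\to\Sigma_m$ be a measurable map with $p\circ\tilde f=\sigma\circ p$, and let $\{\mu_y\}$ be the disintegration of $\mu$ over $p$. A constant $p$ gives $\mu_y=\mu$. Write $h$ for the entropy of $\mu$ relative to the factor $p$, and put
\[\chi=\int\log\|f_{\omega_1}'(z)\|\,d\mu(\omega,z).\]
Our starting point is the following result.

\begin{thm}[{\cite[Theorem A]{Na}}]\label{exact}
There is a constant $\alpha$ such that, for $p_*\mu$-a.e.\ $y$ and $\Pi_*\mu_y$-a.e.\ $z$,
\[\lim_{R\to0}\frac{\log\Pi_*\mu_y(B(z,R))}{\log R}=\alpha.\]
Moreover, $\alpha\chi$ is the conditional projection entropy $h_{\Pi,p}(\tilde f,\mu)$.
\end{thm}

\subsection{Statements of main results}
\begin{thmA}
Let $G$ be an expanding rational semigroup satisfying {\rm(NR)}. Let $\mu$ be any ergodic measure and $p$ any factor as above, and suppose that $\alpha\ne0$. Then
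\[\alpha=\begin{cases}\min\{1,h/\chi\}&\text{if $\Pi_*\mu$ is carried by finitely many circles},\\
\min\{2,h/\chi\}&\text{otherwise}.\end{cases}\]
If $\alpha<\min\{2,h/\chi\}$, then some composition of three generators maps a circle into a circle.
\end{thmA}

\begin{rem}
\begin{itemize}
\item The case $\alpha=0$ has to be set aside. If two generators share a repelling fixed point, then measures of entropy $\log2$ project to a Dirac mass. We do not classify the measures with $\alpha=0<h$. By Lemma~\ref{basic}(c) below, $\alpha>0$ whenever $h$ exceeds the entropy, relative to $p$, of the process $(\omega_n)$. In particular this holds if $h>\log m$.
\item If $f_u$ maps a circle into a circle, then its critical values are symmetric with respect to the latter. Each of their cross-ratios is then the complex conjugate of one of them. For $|u|=3$ these cross-ratios are not all constant in the families of Remark~\ref{generic}, so this happens only on a real-algebraic set of positive codimension.
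\end{itemize}
\end{rem}

For a positive probability vector $(a_1,\dots,a_m)$, let $\nu$ be the {\it balanced measure} of Boyd~\cite{Bo} and Sumi~\cite{S2}. It is a probability measure with support $J$ such that $\nu=\sum_i(a_i/d_i)f_i^*\nu$. Work in an affine chart containing $J$, let $I$ run over the dyadic squares of side $2^{-t}$, and put
\[\tau_\nu(q)=\liminf_{t\to\infty}\frac{\log\sum_I\nu(I)^q}{\log2^{-t}},\qquad
D_\infty=\liminf_{t\to\infty}\frac{\log\max_I\nu(I)}{\log 2^{-t}}.\]
The value of $\tau_\nu(q)$ predicted by thermodynamic formalism (compare \cite{JS}) is
\[T(q)=\inf_{\mu\text{ ergodic}}\frac{q\beta(\mu)-h(\mu)}{\chi(\mu)},\qquad
\beta(\mu)=\int\log\frac{d_{\omega_1}}{a_{\omega_1}}\,d\mu.\]

\begin{thmB}
Let $G$ be an expanding rational semigroup satisfying {\rm(NR)}, and suppose that no composition of three generators maps a circle into a circle. Then every balanced measure $\nu$ satisfies
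\[\tau_\nu(q)=\min\{T(q),\ 2(q-1),\ qD_\infty\}\qquad\text{for all }q>1.\]
Moreover $D_\infty>0$, so the last term can be omitted for $q$ close to $1$.
\end{thmB}

A linear piece of this kind was found by Usuki~\cite{Us} for M\"obius IFSs on the line.

\subsection{Structure of the paper}
Section~2 contains the entropy estimates and the complex-analytic consequences of (NR). In Section~3 we assume $0<\alpha<h/\chi$. We first show that the projected measure is almost invariant under small translations at many scales, which gives $\alpha\ge1$. We then distinguish two cases, according to whether the conditional measures given the past lie on straight lines in the linearizing coordinates. If they do not, a sum-product estimate gives $\alpha=2$. If they do, analytic continuation shows that these lines are circles on the sphere. Theorem B follows from Theorem A by a variational argument.

The multiscale use of entropy follows Hochman~\cite{Ho}. The comparison of an ergodic measure with a product of its block marginals is as in \cite{JR}. The factorization of derivatives along blocks is due to Bourgain and Dyatlov~\cite{BD}. The idea of separating compositions by their nonlinearities appears, for real IFSs, in \cite{BKT}.

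\section{Preliminaries}
From now on (NR) is assumed, and logarithms of positive numbers have base $2$. The letters $c,C$ denote positive constants which may change from line to line. After a M\"obius conjugation, unnecessary for polynomials, $\infty$ belongs to the postcritical set. We use the Euclidean metric, and write $[z]_t$ for the dyadic square of side $2^{-\lfloor t\rfloor}$ containing $z$.

\subsection{Branches and entropy estimates}
Let $\rho_0$ be smaller than the distance from $J$ to the postcritical set. A {\it branch of length $n$ at $z\in J$} is a word $u$ of length $n$ together with a holomorphic inverse $\ph$ of $f_u$ on $B(z,\rho_0)$. We denote it by $\ph$. Its {\it last $k$ steps} form the branch $f_{u_1\cdots u_{n-k}}\circ\ph$, with word $u_{n-k+1}\cdots u_n$. By expansion and Koebe's theorem, branches have uniformly bounded distortion on $B(z,\rho_0/2)$, and $c2^{-Cn}\le|\ph'|\le C2^{-cn}$ there. Fix $\rho>0$ so small that every branch at $z$, including the identity, maps $B(z,2\rho)$ into $B(\ph(z),\rho_0/4)$.

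Let $\PP$ be the natural extension of $\mu$. It is an ergodic measure on orbits $(\omega_n,z_n)_{n\in\Z}$, where $z_n=f_{\omega_n}(z_{n-1})\in J$. The factor $p$ generates an invariant $\sigma$-algebra $\cY$, with conditional measures $\PP^y$. The law of $z_0$ under $\PP^y$ is $\nu^y=\Pi_*\mu_y$. {\it All entropies $H$ and mutual informations $I$ under $\PP$ are conditioned on $\cY$}, and we omit this from the notation.

Partition $J$ into finitely many Borel {\it cells} of diameter much smaller than $\rho$, and mark in each cell a point, its {\it centre}. Put
\[s_n=(\text{cell of }z_{n-1},\ \omega_n,\ \text{cell of }z_n).\]
If the cells are small enough, the block $s_{k+1}^n=s_{k+1}\cdots s_n$ determines the branch $\ph_k^n$, at the centre of the cell of $z_n$, which sends $z_n$ to $z_k$. We count this {\it terminal cell} as part of the branch, and write $|\ph|$ for the modulus of $\ph'$ at its centre. Let
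\[\cP_n=\sigma(s_k\colon k\le n)\vee\cY,\qquad\cF_n=\sigma(s_k\colon k>n)\vee\cY.\]
The point $z_n$ is $\cF_n$-measurable, so the process $(s_n)$ is generating. Hence $H(s_1^n\mid\cP_0)=H(s_1^n\mid\cF_n)=nh$ and $H(s_1^n)=nh+o(n)$. It follows that
\begin{equation}\label{info}
I(s_1^n;\cP_0)=I(s_1^n;\cF_n)=o(n).
\end{equation}
This will replace independence. Let $\nu_n^-$ be the conditional law of $z_n$ given $\cP_n$, and put $\delta=h-\alpha\chi$.

\begin{lem}\label{basic}
The following hold. In {\rm(a)} and {\rm(b)} the errors are in $L^1$.
\begin{itemize}
\item[(a)] $-\log|\ph_0^n|=\chi n+o(n)$, and both $-\log\PP^y(s_1^n)$ and $-\log\PP^y(\ph_0^n)$ equal $hn+o(n)$.
\item[(b)] Both $-\log\nu^y([z_0]_t)$ and $-\log\nu_0^-([z_0]_t)$ equal $\alpha t+o(t)$. In particular, if $\alpha>0$ then $\nu_0^-$ has almost surely no atoms.
\item[(c)] $H(\omega_1\cdots\omega_n\mid[z_0]_{\chi n})=\delta n+o(n)$. In particular, $\delta\ge0$.
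\end{itemize}
\end{lem}
\begin{proof}
(a) The first two statements are the ergodic theorem and the conditional Shannon--McMillan theorem. The branch $\ph_0^n$ and the point $z_n$ determine $s_1^n$, so $H(\ph_0^n)\ge H(s_1^n\mid\cF_n)=nh$. Thus the nonnegative function $\log(\PP^y(\ph_0^n)/\PP^y(s_1^n))$ has mean $o(n)$.

(b) The first statement is a standard consequence of Theorem~\ref{exact}. A block of length $Ct$ determines $z_0$ up to $2^{-t}$, so $I([z_0]_t;\cP_0)=o(t)$ by \eqref{info}. This is the mean of $\log(\nu_0^-([z_0]_t)/\nu^y([z_0]_t))$, whose negative part has bounded mean.

(c) By (a), $H([z_0]_{\chi n}\mid\ph_0^n)=o(n)$. Hence $H(\ph_0^n\mid[z_0]_{\chi n})=\delta n+o(n)$. Distinct branches $\ph$ with the same word and terminal cell have disjoint images, each containing a disc of radius $c|\ph|$. By (a) and comparison of areas, the entropy of $\ph_0^n$ given its word and $[z_0]_{\chi n}$ is $o(n)$.
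\end{proof}

\subsection{Leaves and separation of branches}
Write $\cN\ph=\ph''/\ph'$. Consider any backward orbit $(\omega_k,z_k)_{k\le0}$ in $J$. Put $g_k=f_{\omega_{1-k}}$, and let $\ph_k$ be the branch at $z_0$ sending $z_0$ to $z_{-k}$. By the chain rule, $\cN\ph_{k+1}-\cN\ph_k=O(2^{-ck})$ on $B(z_0,\rho)$. So
\[L=\lim_{k\to\infty}\frac{\ph_k-z_{-k}}{\ph_k'(z_0)}\]
exists, with uniform exponential convergence. It is univalent and depends continuously on the orbit.

Let $L_{(k)}$ be the same function for the orbit ending at $z_{-k}$, and put $\Psi_k(t)=L_{(k)}^{-1}(\ph_k'(z_0)t)$. These functions are univalent on discs whose radii tend to infinity, and
\[\Psi_{k-1}=g_k\circ\Psi_k,\qquad\Psi_k(0)=z_{-k}.\]
Hence they all extend meromorphically to $\C$. We call $\Psi=\Psi_0$ the {\it leaf} of the backward orbit, as in \cite{LM}.

By (NR), an orbit outside $E$ meets at most one critical point. So the local degrees of the maps $f_u$ outside $E$ are bounded. If $\Psi_k$ omitted a value outside $E$, then $\Psi_l$ would omit more than two values for large $l$, contrary to Picard's theorem. Thus $\Psi_k(\C)=\sph\setminus E$, and the set of critical values of $\Psi$ is
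\begin{equation}\label{cv}
\bigcup_{k\ge1}g_1\circ\dots\circ g_{k-1}(V(g_k)).
\end{equation}

\begin{lem}\label{leaf}
Distinct backward orbits have distinct leaves.
\end{lem}
\begin{proof}
Suppose that $\Psi=\tilde\Psi$. By \eqref{cv} and (NR), the two orbits have the same letters $\omega_k$. Choose $t$ such that $\Psi_2(t)$ is a critical point of $g_2$, and put $v=\Psi_1(t)\in V(g_2)$. Since $t$ is critical for $\tilde\Psi$, some $\tilde\Psi_l(t)$ is critical for $g_l$. As $\tilde\Psi(t)=g_1(v)$, (NR) gives $l=2$ and $\tilde\Psi_1(t)=v$. Again by (NR), $g_1$ is injective near $v$. So $\Psi_1=\tilde\Psi_1$ near $t$, hence everywhere. By induction $\Psi_k=\tilde\Psi_k$ for all $k$, and we evaluate at $0$.
\end{proof}

Given $r\in\mathbb N$ and $C_0>0$, put $|F|_z=\max_{0\le j\le r}|F^{(j)}(z)|$. A nonzero holomorphic function $F$ is {\it regular at $z$} if $\sup_{B(z,\rho)}|F|\le C_0|F|_z$.

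\begin{pro}\label{sep}
The constants $r$ and $C_0$ can be chosen so that, for any two distinct branches $\ph,\psi$ of length $n$ at a point $z\in J$:
\begin{itemize}
\item[(a)] $\ph-\psi$ is regular at $z$, and $|\ph-\psi|_z\ge2^{-C_0n}$;
\item[(b)] if the last $k$ steps of $\ph$ and $\psi$ differ and $n\ge k+C_0$, then $\cN\ph-\cN\psi$ is regular at $z$, and $|\cN\ph-\cN\psi|_z\ge2^{-C_0k}$.
\end{itemize}
\end{pro}
\begin{proof}
Suppose first that $\ph$ and $\psi$ differ in the very last step. This property passes to limits, because distinct preimages of a point of $J$ under a generator are uniformly separated. There are $r,n_0,c$ such that, if $n\ge n_0$, some derivative of $\cN\ph-\cN\psi$ at $z$ of order at most $r-2$ has modulus at least $c$. Otherwise, a limit would give distinct backward orbits with the same endpoint and with $\cN L=\cN\tilde L$. Then $L=\tilde L$, contrary to Lemma~\ref{leaf}. Since $\cN\ph$ and $\cN\psi$ are uniformly bounded on $B(z,\rho_0/2)$, this proves (b), even with the supremum taken over that larger disc.

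Assume $|\ph'(z)|\ge|\psi'(z)|$. The $r$-jet of $(\ph-\ph(z))/\ph'(z)$ ranges over a compact set, and the $(r-2)$-jet of $\cN\ph$ depends continuously on it. Hence $|\ph-\psi|_z\ge c|\ph'(z)|$. For $n<n_0$ the same follows by compactness after increasing $r$, since by (NR) distinct words give distinct maps. Also
\[|\ph-\psi|\le|\ph(z)-\psi(z)|+C|\ph'(z)|\quad\text{on }B(z,\rho_0/2).\]
So (a) holds, again on the larger disc.

In general write $\ph=\ph_1\circ\eta$ and $\psi=\psi_1\circ\eta$, where $\ph_1,\psi_1$ differ in the last step. Let $F$ be $\ph_1-\psi_1$ or $\cN\ph_1-\cN\psi_1$. We must estimate $F\circ\eta$ or $(F\circ\eta)\eta'$, respectively. Put $R=|\eta'(z)|\le C$. The $r$-jet of $x\mapsto F(\eta(z)+Rx)$ at $0$ has size at least $cR^r|F|_{\eta(z)}$. On the bounded set $R^{-1}(\eta(B(z,\rho))-\eta(z))$, its Taylor remainder is $O(R^{r+1}|F|_{\eta(z)})$. So this function is bounded there by a constant times the size of its jet. Both claims follow from the bounded distortion of $\eta$ and the lower bound on derivatives of branches.
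\end{proof}

We fix $r$ and $C_0$. By Jensen's formula and Harnack's inequality, there is $r_1$ with the following property. For each $F$ regular at $z$ there is a nonempty set $Z_F$ of at most $r_1$ points such that
\begin{equation}\label{zeros}
|F(x)|\ge c|F|_z\dist(x,Z_F)^{r_1}\qquad\text{for }x\in B(z,\rho/2).
\end{equation}

\subsection{Arcs which are straight in two leaves}
The following rigidity statement is the source of the circles in Theorem A.

\begin{pro}\label{circle}
Let $\Psi,\tilde\Psi$ be the leaves of two backward orbits with the same endpoint and different sequences of letters. Suppose that there are lines $\Lambda,\tilde\Lambda$ through $0$ such that $\Psi|_\Lambda$ and $\tilde\Psi|_{\tilde\Lambda}$ parametrize the same germ of arc at $0$. Then $\Psi_k(\Lambda)$ lies in a circle for all large $k$.
\end{pro}
\begin{proof}
Rotate the variables so that both lines are $\mathbb R$, and write $F^*(t)=\overline{F(\bar t)}$. Let $K_k=\C(\Psi_k)$. These form an increasing sequence of fields of meromorphic functions.

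{\it Step 1: $\Psi^*$ is algebraic over $K_0$.}
The maps $(\Psi,\Psi^*)$ and $(\tilde\Psi,\tilde\Psi^*)$ parametrize the same germ of complex curve in $\sph^2$, namely the complexification of the arc. Let $S$ be the Riemann surface of all irreducible germs of curves obtained from it by analytic continuation. Let $\Theta=(\Theta_1,\Theta_2)\colon S\to\sph^2$ be the natural map. Then
\[(\Psi,\Psi^*)=\Theta\circ P,\qquad(\tilde\Psi,\tilde\Psi^*)=\Theta\circ\tilde P\]
for nonconstant holomorphic maps $P,\tilde P\colon\C\to S$. By uniformization and Picard's theorem, a Riemann surface receiving a nonconstant map from $\C$ is a compact surface of genus at most one with finitely many punctures, and the map omits finitely many points.

By \eqref{cv} and (NR), $\Psi$ has infinitely many critical values, and only finitely many of them are critical values of $\tilde\Psi$. Therefore $\Theta_1$ has finitely many critical values. For large $k$, the map $g=g_1\circ\dots\circ g_k$ thus has three critical points $x_1,x_2,x_3$ whose images are not critical values of $\Theta_1$.

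Normalize the curve $\{(s,x)\colon\Theta_1(s)=g(x)\}$, and let $S'$ be the component receiving $(P,\Psi_k)$. Let $\pi\colon S'\to S$ and $\xi\colon S'\to\sph$ be the projections. The map $\pi$ is a finite map between punctured compact surfaces, so it has finitely many critical points. Every point of $\xi^{-1}\{x_1,x_2,x_3\}$ is critical for $g\circ\xi=\Theta_1\circ\pi$, hence for $\pi$. By Picard's theorem, $\xi$ has no essential singularity at the punctures. The same then holds for $\Theta_1$. This argument also applies to $\Theta_2$, using $\Psi_k^*$ and $g_k^*$. So $\Theta_1$ and $\Theta_2$ are algebraically dependent.

{\it Step 2: every meromorphic function $F$ on $\C$ which is algebraic over $K_0$ belongs to some $K_k$.}
The field $K_k(F)$ defines a compact surface $S_k$ of genus at most one, with a map $\theta_k\colon S_k\to\sph$ of degree $[K_k(F):K_k]$. This degree is nonincreasing, so it equals some $D$ for all large $k$. We consider only such $k$. Then $S_{k+1}$ is the normalization of the whole fibre product of $\theta_k$ and $g_{k+1}$. The sets $C_k=V(\theta_k)$ have at most $2D$ points by the Riemann--Hurwitz formula, and
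\[g_{k+1}(C_{k+1})\subset C_k,\qquad g_{k+1}^{-1}\bigl(C_k\setminus V(g_{k+1})\bigr)\subset C_{k+1}.\]
A point of $C_k\setminus V(g_{k+1})$ would have two preimages in $C_{k+1}$. By (NR), one of them is not a critical value of $\Psi_{k+1}$. All its preimages under $g_{k+2}\circ\dots\circ g_l$ are then simple and lie in $C_l$, which is impossible for large $l$. Hence $C_k\subset V(g_{k+1})$.

A point of $C_{k+1}$ would now lie in $V(g_{k+2})$ and be sent into $V(g_{k+1})$ by $g_{k+1}$, contrary to (NR). So $\theta_{k+1}$ has at most one critical value, and $D=1$.

{\it Step 3: if $K$ is a field with $K_0\subset K\subset K_l$ and $0\le k\le l$, then $K\subset K_k$ or $K_k\subset K$.}
We may assume $0<k<l$. Put $g=g_1\circ\dots\circ g_k$ and $\hat g=g_{k+1}\circ\dots\circ g_l$. Intermediate fields correspond to block systems for the monodromy group of $g\circ\hat g$. By (NR), $g$ maps $V(\hat g)$ injectively into its own regular values. Hence a lasso around $g(v)$, where $v\in V(\hat g)$, moves the points of only one $\hat g$-fibre.

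Lassos around the points of $V(\hat g)$ generate the monodromy of $\hat g$. Their images under $g$ therefore give, for each $\hat g$-fibre, a subgroup which is transitive on that fibre and fixes all other points. So a block meeting two $\hat g$-fibres is a union of $\hat g$-fibres, as required.

{\it Step 4.} By Steps 1 and 2, $K_0^*\subset K_k$ for all large $k$. Applying $*$ gives $K_0\subset K_k^*$. Since $\Psi_k^*$ is algebraic over $K_0$, we also have $K_k^*\subset K_l$ for some $l\ge k$. By Step 3, one of $K_k,K_k^*$ contains the other, and applying $*$ shows that they are equal. Thus $\Psi_k^*=M\circ\Psi_k$ for a M\"obius map $M$. So $\Psi_k(\mathbb R)$ lies in the circle $\{\bar z=M(z)\}$.
\end{proof}

\subsection{Exponential sums}
We use the complex version of Bourgain's sum-product estimate, in the form given by Li, Naud and Pan~\cite{LNP}.

\begin{thm}\label{sp}
For every $\kappa>0$ there are $k\in\mathbb N$ and $\eps>0$ such that the following holds for $\eta\in\C$ of sufficiently large modulus. Let $\lambda_1,\dots,\lambda_k$ be measures of mass at most one on $\{1/4\le|\zeta|\le4\}$. Suppose that each of them gives mass at most $R^\kappa$ to the $R$-neighbourhood of every straight line, for all $R\in[|\eta|^{-1},|\eta|^{-\eps}]$. Then
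\[\Bigl|\int e^{2\pi i\operatorname{Re}(\eta\zeta_1\cdots\zeta_k)}\,d\lambda_1\cdots d\lambda_k\Bigr|\le|\eta|^{-\eps}.\]
\end{thm}

\begin{lem}\label{sector}
Theorem~\ref{sp} remains true, with different $k$ and $\eps$, for measures on $\{1/2\le|\zeta|\le2\}$ which in the same range of $R$ satisfy only
\[\lambda_i\{\zeta\colon\dist(\arg\zeta,\vartheta+\pi\Z)\le R\}\le R^\kappa\qquad\text{for all }\vartheta\in\mathbb R.\]
\end{lem}
\begin{proof}
Let $U$ be the $R$-neighbourhood of a line. By Cauchy--Schwarz, the square of $(\lambda_1\times\lambda_2)\{\zeta_1\zeta_2\in U\}$ is at most the measure of the triples with $\zeta_1\in\zeta_2^{-1}U\cap\tilde\zeta_2^{-1}U$. Either the arguments of $\zeta_2$ and $\tilde\zeta_2$ agree modulo $\pi$ up to $R^{1/2}$, or this intersection has diameter $O(R^{1/2})$. So these triples have measure $O(R^{\kappa/2})$. Now group the factors in pairs and apply Theorem~\ref{sp} with $\kappa/5$.
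\end{proof}

\section{Proofs}
In Sections 3.1--3.4 we assume that $\alpha>0$ and $\delta>0$.

\subsection{Entropy of branches at small scales}
Let $n$ be large and put $\ph=\ph_0^n$. Let $Q_t$ consist of the terminal cell of $\ph$ and the dyadic cube of side $2^{-t}$ in $\C^{r+1}$ which contains the $r$-jet of $\ph$ at the centre. By Proposition~\ref{sep}(a), branches with the same $Q_t$ differ by $O(2^{-t})$ on the disc of radius $\rho$ about the centre. Moreover, $Q_{Kn}$ determines $\ph$ for some integer $K$. Put
\[t_0=\Bigl\lfloor\Bigl(\chi+\frac{\delta}{4r+4}\Bigr)n\Bigr\rfloor,\qquad t_1=Kn,\]
and increase $K$ so that $t_1\ge2t_0$.

\begin{lem}\label{scales}
For large $n$ we have $H(\ph\mid Q_{t_0})\ge\delta n/3$. Moreover,
\[I(\ph;z_n\mid Q_{t_0})=o(n),\qquad I(\ph;[z_0]_{2t_1}\mid Q_{t_0})=o(n).\]
\end{lem}
\begin{proof}
Put $Q=Q_{\lfloor\chi n\rfloor}$. The jet of $\ph$ is within $C|\ph|$ of $(z_0,0,\dots,0)$. So each of $Q$ and $[z_0]_{\chi n}$ has entropy $o(n)$ given the other, and $H(\ph\mid Q)=\delta n+o(n)$. The first claim follows, since $H(Q_{t+1}\mid Q_t)\le2r+2$. The second follows from \eqref{info}, because $Q_{t_0}$ is a function of $\ph$.

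For the third, put $t=2t_1-\chi n$. Lemma~\ref{basic} and \eqref{info} give
\begin{align*}
H([z_0]_{2t_1}\mid Q)&=\alpha t+o(n),\\
H([z_0]_{2t_1}\mid\ph)&=H([z_n]_t\mid\ph)+o(n)=\alpha t+o(n).
\end{align*}
Hence $I(\ph;[z_0]_{2t_1}\mid Q)=o(n)$. By the chain rule, replacing $Q$ by the finer function $Q_{t_0}$ of $\ph$ does not increase this quantity.
\end{proof}

\subsection{The dimension is at least one}
\begin{pro}\label{one}
We have $\alpha\ge1$.
\end{pro}
\begin{proof}
A {\it window} is a triple $(t,y,Q)$, where $t$ is a uniformly chosen integer in $[t_0,t_1]$ and $(y,Q)$ is distributed as $(y,Q_t)$. Put $\PP_Q=\PP^y(\,\cdot\mid Q_t=Q)$. For a large integer $M$, let $e=e(t,y,Q)$ be the entropy of $[z_0]_t$ given $[z_0]_{t-M}$ under $\PP_Q$.

{\it Step 1: $e$ is close to $\alpha M$ for most windows.} We claim that
\begin{equation}\label{uniform}
\limsup_{n\to\infty}\EE|e-\alpha M|=o(M)\qquad\text{as }M\to\infty.
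\end{equation}
Dropping the conditioning on $Q$ and telescoping in $t$ gives $\limsup_n\EE e\le\alpha M$.

For the lower bound, let $j=j(t)$ be the first time $j\ge n$ with $|\ph_0^j|\le2^{M-t}$. With probability tending to one, $|\ph|>2^{M-t_0}$, and then $|\ph_0^j|\ge c2^{M-t}$. In that case the entropy of $[z_0]_t$ given $[z_0]_{t-M}$, under the conditional measure given $\cP_j$, is at least $H_M(\nu_j^-)-C$. Here $H_M$ denotes entropy with respect to the squares of side $2^{-M}$. Also $j\le Cn$, and each $j$ arises from boundedly many $t$. By concavity of conditional entropy and stationarity,
\[\limsup_n\EE(\alpha M-e)^+\le C\,\EE\bigl(\alpha M-H_M(\nu_0^-)\bigr)^++C.\]
This is $o(M)$ by Lemma~\ref{basic}(b), and \eqref{uniform} follows.

{\it Step 2: choice of windows.} Fix $\eps>0$. For fixed $l$, Lemma~\ref{scales} gives
\[\sum_{t=t_0}^{t_1}H(Q_{t+l}\mid Q_t)\ge l\delta n/3-O(l^2).\]
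In each window the entropy of $Q_{t+l}$ is at most $(2r+2)l$. So there is $c_1>0$, independent of $l$, such that for a proportion at least $c_1$ of the windows this entropy is at least $c_1l$. Fix $l$ large. Under $\PP_Q$, such a window cannot give mass $1-o(1)$ to a set of jets of diameter $2^{-t-l+1}$.

Since $\nu_0^-$ has no atoms, \eqref{zeros} shows that $\EE\sup_F\nu_0^-\{|F|<\eta|F|_z\}\to0$ as $\eta\to0$. Here $F$ runs over the functions regular at the centre $z$ of the cell. The law of $z_n$ under $\PP_Q$ is a mixture of the measures $\nu_n^-$. We may therefore fix $\eta>0$ such that, outside a proportion $c_1/4$ of the windows,
\begin{equation}\label{nonzero}
\PP_Q\{|F(z_n)|<\eta|F|_z\}\le\e\text{ for all such }F .
\end{equation}

Next fix $M$ large in terms of $l$ and $\eta$. By the chain rule and Lemma~\ref{scales},
\[\sum_{t=t_0}^{t_1}I(Q_{t+3M};z_n\mid Q_t)=o(n),\]
and the same holds with $[z_0]_{2t_1}$ in place of $z_n$. We apply Pinsker's inequality. For a proportion $1-o(1)$ of the windows, and for atoms $A$ of $Q_{t+3M}$ of total $\PP_Q$-mass $1-o(1)$, conditioning $\PP_Q$ on $A$ changes the law of $z_n$, and that of $[z_0]_{2t_1}$, by $o(1)$ in total variation.

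Thus, for a proportion at least $c_1/2$ of the windows, \eqref{nonzero} holds and there are two such atoms $A,A'$ at distance at least $2^{-t-l}$. Pick branches $\psi\in A$ and $\tilde\psi\in A'$. By the choice of $t_0$, we may also assume that $2^{-t}/|\psi|=o(1)$. The function $F=\tilde\psi-\psi$ is regular, and $c2^{-t-l}\le|F|_z\le C2^{-t}$.

{\it Step 3: approximate translation invariance.} Fix such a window. The choice of $A$ and $A'$ gives a coupling $(X_0,Z_0,X_1)$ with the following properties. The variables $X_0$ and $X_1$ have the $\PP_Q$-law of $z_0$, the variable $Z_0$ has the $\PP_Q$-law of $z_n$, and with probability $1-o(1)$,
\[|X_0-\psi(Z_0)|+|X_1-\tilde\psi(Z_0)|\le C2^{-t-3M}.\]
Glue $2^M$ copies of this coupling into a stationary chain $(X_i,Z_i,X_{i+1})$. With probability $1-o(1)$ the estimate holds at every step. In that case $|Z_i-Z_0|\le C2^{M-t}/|\psi|=o(1)$, and so
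\[X_i=X_0+iF(Z_0)+O(2^{-t-2M})\qquad(0\le i<2^M).\]
By \eqref{nonzero}, with probability at least $1-2\eps$ these $2^M$ points lie in $O(1)$ squares of side $2^{M-t}$, and $O_{l,\eta}(1)$ of them lie in each square of side $2^{-t}$.

Choose $i$ uniformly and independently of the chain. Then $X_i$ has the $\PP_Q$-law of $z_0$. Conditioning on the chain gives
\[e\ge(1-2\eps)M-O_{l,\eta}(1).\]
This holds for a proportion $c_1/2$ of the windows, so \eqref{uniform} implies $\alpha\ge1-2\eps$.
\end{proof}

\subsection{The non-rectilinear case}
Let $L_n$ be the function $L$ of Section~2.2 defined by the branches $\ph_k^n$, $k\to-\infty$, at the centre $z$ of the cell of $z_n$. It is $\cP_n$-measurable. Up to affine maps, it equals both $L_0\circ\ph_0^n$ and the local inverse of the leaf of $(\omega_k,z_k)_{k\le n}$. Also
\begin{equation}\label{lin}
\frac{\ph_0^n-\ph_0^n(z)}{(\ph_0^n)'(z)}=L_n+O(2^{-cn}).
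\end{equation}
We call $\mu$ {\it rectilinear} if, almost surely, $(L_0)_*\nu_0^-$ is carried by a straight line.

\begin{lem}\label{nc}
Suppose that $\mu$ is not rectilinear. There are $\kappa>0$ and events $\Omega_j$ with $\PP(\Omega_j)\to1$ such that, for a.e.\ $y$ and all $s\ge j$,
\[\PP^y(\Omega_j\cap\{z_0\in A\})\le2^{-\kappa s}\]
whenever $A$ is the part of a cell, with centre $z$, defined by one of the following conditions:
\begin{itemize}
\item[(i)] $|F|\le2^{-s}|F|_z$, where $F$ is regular at $z$;
\item[(ii)] $\dist(\arg(\ph'/\psi'),\pi\Z)\le2^{-s}$, where $\ph,\psi$ are branches at $z$ such that $\cN\ph-\cN\psi$ is regular and $|\cN\ph-\cN\psi|_z\ge2^{-s/2}$.
\end{itemize}
\end{lem}
\begin{proof}
Call a time $i$ {\it good} if $(L_i)_*\nu_i^-$ gives mass at most $1-\eta_0$ to the $\eta_0$-neighbourhood of every line. For small $\eta_0>0$ this has positive probability. Choose $\eta$ much smaller than $\eta_0$. Call a set {\it $u$-flat} if its intersection with any disc of radius $R\in[2^{-2u},2^{-u}]$ lies within $\eta R$ of a line.

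Let $A$ be $u$-flat, with $u$ large. Let $\Gamma_i$ be the event that $A$ meets the set of values of $z_0$ compatible with $s_1^i$. That set lies in a disc of radius $R_i=C|\ph_0^i|$, and the events $\Gamma_i$ decrease. Call $i$ {\it useful} if it is good and $R_i\in[2^{-2u},2^{-u}]$.

If $i$ is useful and $\Gamma_{i+M}$ occurs, then by \eqref{lin} the point $L_i(z_i)$ lies within $C(\eta+2^{-cM}+2^{-ci})$ of a line determined by $\cP_i$. For a fixed large $M$ we therefore have
\[\PP(\Gamma_{i+M}\mid\cP_i)\le(1-\eta_0)\mathbf 1_{\Gamma_i}\]
at useful times. Apply this along each residue class modulo $M$. The $\PP^y$-probability that $z_0\in A$ and that there are at least $c_2u$ useful times is then at most $M(1-\eta_0)^{c_2u/M}$. By the ergodic theorem, for a suitable $c_2>0$ there are almost surely at least $c_2u$ useful times for all large $u$.

It remains to cover the sets in (i) and (ii), for large $s$, by boundedly many $u$-flat sets with $u\ge cs$. A disc of radius at most $\eta2^{-2u}$ is $u$-flat, so (i) follows from \eqref{zeros}.

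For (ii), let $F$ be a holomorphic logarithm of $\ph'/\psi'$, divided by $|\cN\ph-\cN\psi|_z$. Put $b=2^{-s/2}$. By bounded distortion, $A$ is covered by boundedly many sets $\{|\operatorname{Im}F-a|\le b\}$. By \eqref{zeros}, the part where $|F'|<b^{1/8}$ is covered by $r_1$ discs of radius $Cb^{1/(8r_1)}$. Since $F''$ is bounded, Taylor's formula shows that in any disc of radius $R\in[b^{1/2},b^{1/4}]$ the remaining part lies within
\[Cb^{-1/8}(b+R^2)\le Cb^{1/8}R\]
of a line. So that part is $(s/8)$-flat.
\end{proof}

\begin{pro}\label{two}
If $\mu$ is not rectilinear, then $\alpha=2$.
\end{pro}
\begin{proof}
Suppose that $\alpha<2$. We construct an event whose measure, under a product of block distributions, is both at least $2^{-o(n)}$ and exponentially small.

{\it Step 1: blocks.} Let $k$ and $\eps$ be given by Lemma~\ref{sector} for the exponent $\kappa_1$ in \eqref{arg} below. That exponent will depend only on $G$, $\mu$ and $p$. Let $\tau=\lfloor\eps_1n\rfloor$, where $\eps_1>0$ is small in terms of $k$, and put $\ell=\lceil6\tau/\chi\rceil$.

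By Lemma~\ref{scales}, there is $t\in[t_0,t_1]$ with $H(Q_{t+\tau}\mid Q_t)\ge c\tau$. Each atom of $Q_t$ contains at most $2^{(2r+2)\tau}$ atoms of $Q_{t+\tau}$. Hence, with probability bounded away from zero,
\begin{equation}\label{light}
\PP^y(Q_{t+\tau}\mid Q_t)\le2^{-c\tau}.
\end{equation}
Put $N=\lfloor t/\chi\rfloor$, and cut $s_1^{N+\ell}$ into consecutive blocks
\[u,\ a_0,\ b_1,\ a_1,\ \dots,\ b_k,\ a_k,\ v.\]
Here $u$ has length $n$, and the blocks after $a_0$ have length $\ell$. If $\eps_1$ is small, $a_0$ has length at least $\ell$. For a block $w$, let $\ph_w$ be its branch, and let $x_w\in J$ be the image under $\ph_w$ of the centre of the terminal cell.

For a suitable deterministic error $o(n)$, the following hold with probability tending to one, by Theorem~\ref{exact} and Lemma~\ref{basic}.
\begin{itemize}
\item[(T1)] Each block satisfies $|\ph_w|=2^{-\chi|w|+o(n)}$. Also $\PP^y(s_1^{N+\ell})\le2^{o(n)}\prod_w\PP^y(w)$, where $w$ runs over the blocks.
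\item[(T2)] $\nu^y(B(z_0,2^{-s}))=2^{-\alpha s+o(n)}$ for $s=t$ and $s=t+4\tau+1$.
\item[(T3)] The $\PP^y$-law of $z_N$ gives mass at most $2^{-\alpha s+o(n)}$ to $B(x_v,3\cdot2^{-s})$, for $s=3\tau$ and $s=4\tau$.
\item[(T4)] For $o(n)\le j\le\ell$, the last $j$ steps of each $\ph_{b_i}$ have $\PP^y$-probability at most $2^{-hj/2}$.
\item[(T5)] Given $y$ and $a_i$, the event $\Omega_{\lceil\sqrt n\rceil}$, shifted to the beginning of $a_i$, has probability at least $1/2$.
\end{itemize}
Fix $y$ for which \eqref{light} and (T1)--(T5) hold together with $\PP^y$-probability at least $c$. Restrict the $\PP^y$-law of each block to the values which satisfy those of these conditions that involve only that block. Let $\mathbb Q$ be the product of the restricted laws. We consider only tuples in which the cells of consecutive blocks match.

{\it Step 2: linearization.} Choose a branch $\psi_Q$ in each atom $Q$ of $Q_t$. Let $Q$ be the atom containing $\ph_u$. Put $w=a_0b_1\cdots b_ka_k$, and let $z$ be the centre of its terminal cell. Define
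\begin{gather*}
b(u)=2^t(\ph_u-\psi_Q)(x_{a_0}),\qquad Z(v)=\frac{\ph_{a_k}(x_v)-x_{a_k}}{\ph_{a_k}'(z)},\\
\zeta_i=(\ph_{a_{i-1}}\circ\ph_{b_i})'(x_{a_i}),\qquad
\zeta=2^t\psi_Q'(x_{a_0})\,\zeta_1\cdots\zeta_k\,\ph_{a_k}'(z).
\end{gather*}
Then $|b(u)|\le C$ and $|\zeta|=2^{o(n)}$. The images of $\ph_{a_i}$ and $\ph_v$ have diameter at most $2^{-6\tau+o(n)}$. Write $z_0=\psi_Q(z_n)+(\ph_u-\psi_Q)(z_n)$. The chain rule and bounded distortion give
\begin{equation}\label{affine}
2^t\bigl(z_0-\psi_Q(x_w)\bigr)=\zeta Z(v)+b(u)+O(2^{-5\tau}).
\end{equation}
By comparison of $\nu^y$-measures, the points satisfying (T2) in a disc of radius $2^{-t+o(n)}$ can be covered by $2^{4\alpha\tau+o(n)}$ discs of radius $2^{-t-4\tau}$. So there are sets $Y(Q,w)$, each a union of at most $2^{4\alpha\tau+o(n)}$ discs of radius $2^{-4\tau}$, such that the orbits selected in Step 1 satisfy
\begin{equation}\label{event}
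Z(v)+\zeta^{-1}b(u)\in Y(Q,w).
\end{equation}
By (T1), the event \eqref{event} has $\mathbb Q$-measure at least $2^{-o(n)}$.

{\it Step 3: non-concentration under $\mathbb Q$.} The point $x_{a_i}$ is within $2^{-6\tau+o(n)}$ of the point of the orbit at the beginning of $a_i$. So by (T5), for $2\sqrt n\le s\le5\tau+2$, the $\mathbb Q$-measure of the $a_i$ for which $x_{a_i}$ satisfies a given condition (i) or (ii) of Lemma~\ref{nc} is $O(2^{-\kappa s})$.

Given $(Q,a_0)$, let $\theta$ be the image under $b$ of the conditional law of $u$ given $Q$, restricted as above. By \eqref{light}, the pairs $(u,\tilde u)$ whose jets are within $2^{-t-\tau}$ of each other have measure $O(2^{-c\tau})$. For every other pair, apply (i) to $\ph_u-\ph_{\tilde u}$ with $s=\tau$. By Markov's inequality, outside a set of $(Q,a_0)$ of exponentially small measure,
\begin{equation}\label{spread}
(\theta\times\theta)\{|b-\tilde b|\le2^{-2\tau}\}\le2^{-c\tau}.
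\end{equation}

Next let $s$ be an integer in $[\eps\tau/2-2,5\tau+2]$, and put $j=\lfloor c_3s\rfloor$ with $c_3=\min\{1/(2C_0),1/\chi\}$. By (T4), the pairs $(b_i,\tilde b_i)$ whose branches share the last $j$ steps have measure at most $2^{-hj/2}$. For every other pair, Proposition~\ref{sep}(b) allows us to apply (ii) to $\ph_{a_{i-1}}\circ\ph_{b_i}$ and $\ph_{a_{i-1}}\circ\ph_{\tilde b_i}$. So the triples $(b_i,\tilde b_i,a_i)$ with
\[\dist\bigl(\arg(\zeta_i/\tilde\zeta_i),\pi\Z\bigr)\le2^{-s}\]
have measure $O(2^{-5\kappa_1s})$, where $5\kappa_1=\min\{\kappa,hc_3/2\}$.

By Markov's inequality and summation over $s$, outside a set of $(a_{i-1},a_i)$ of exponentially small measure, the corresponding pairs $(b_i,\tilde b_i)$ have measure at most $2^{-3\kappa_1s}$ for all these $s$. Taking square roots, we get
\begin{equation}\label{arg}
\mathbb Q\{b_i\colon\dist(\arg\zeta_i,\vartheta+\pi\Z)\le R\}\le R^{\kappa_1}
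\end{equation}
for all $\vartheta$ and all $R\in[2^{-5\tau},2^{-\eps\tau/2}]$.

{\it Step 4: an $L^2$ estimate.} Fix $Q,a_0,\dots,a_k$ satisfying \eqref{spread} and \eqref{arg}. Let $\theta_\zeta$ be the image of $\theta$ under multiplication by $\zeta^{-1}$. For $2^{3\tau}\le|\xi|\le2^{4\tau}$ we claim that
\begin{equation}\label{decay}
\int|\widehat{\theta_\zeta}(\xi)|^2\,d\mathbb Q(b_1,\dots,b_k)\le2^{-c\tau}.
\end{equation}
The left side is the integral of $e^{2\pi i\operatorname{Re}(\bar\xi(b-\tilde b)/\zeta)}$ with respect to $\theta\times\theta\times\mathbb Q$. By \eqref{spread}, we may assume $|b-\tilde b|>2^{-2\tau}$. Split the range of each $|\zeta_i|$ into $O(n)$ dyadic intervals, and rescale $\zeta_i^{-1}$ to have modulus in $[1/2,2]$. In each of the $O(n^k)$ resulting integrals, the coefficient $\eta$ satisfies $2^{\tau/2}\le|\eta|\le2^{5\tau}$. So \eqref{arg} and Lemma~\ref{sector} give \eqref{decay}.

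Let $\varrho$ be the $\mathbb Q$-law of $Z(v)$. By (T3), for $s=3\tau$ and $s=4\tau$,
\[\int_{|\xi|\le2^s}|\widehat\varrho|^2\le C2^{2s}\sup_x\varrho(B(x,2^{-s}))\le2^{(2-\alpha)s+o(n)}.\]
Take a nonnegative Schwartz function which is positive on the closed unit disc and whose Fourier transform is supported in that disc. Convolve with it at scale $2^{-4\tau}$. The Cauchy--Schwarz inequality and Plancherel's theorem give
\[(\varrho*\theta_\zeta)(Y(Q,w))^2\le2^{-4(2-\alpha)\tau+o(n)}\int_{|\xi|\le2^{4\tau}}|\widehat\varrho|^2\,|\widehat{\theta_\zeta}|^2.\]
Integrate over $b_1,\dots,b_k$ and split the integral at $|\xi|=2^{3\tau}$. By \eqref{decay}, the result is at most $2^{o(n)}(2^{-(2-\alpha)\tau}+2^{-c\tau})$. Hence \eqref{event} has exponentially small $\mathbb Q$-measure, contrary to Step 2.
\end{proof}

\subsection{The rectilinear case}
\begin{pro}\label{rect}
If $\mu$ is rectilinear, then $\Pi_*\mu$ is carried by finitely many circles, and some composition of three generators maps a circle into a circle.
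\end{pro}
\begin{proof}
Since $\nu_n^-$ has no atoms, the line carrying $(L_n)_*\nu_n^-$ is unique. Its preimage $\gamma_n$ under $L_n$ is $\cP_n$-measurable, and $f_{\omega_n}$ maps the germ of $\gamma_{n-1}$ at $z_{n-1}$ onto the germ of $\gamma_n$ at $z_n$. Let $S_n$ be the Schwarz function of $\gamma_n$, that is, the holomorphic function with $S_n(z)=\bar z$ on $\gamma_n$. It is uniformly bounded on a fixed neighbourhood of the cell of $z_n$. Fix $j\ge1$, and let $X_n$ be the $j$-jet of $S_n$ at $z_n$. We will show that $X_0$ is determined by the future.

{\it Step 1: $X_0$ has small entropy given the future.} Let $X^{(n)}$ be the dyadic cube of side $2^{-\lfloor c_4n\rfloor}$ containing $X_0$, where $c_4>0$ is small. For a large integer $A$, let $W_0=s_{n+1}^{An}$. Let $W_1,\dots,W_j$ be copies of it such that $W_0,\dots,W_j$ are conditionally independent given $\cP_n$, and put $W=(W_0,\dots,W_j)$.

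The corresponding copies of $z_0$ lie on $\gamma_0$, within $C2^{-cn}$ of each other. Since $\nu_n^-$ has no atoms, their mutual distances are at least $2^{-Cn}$ with probability tending to one. The divided differences of $\bar z$ at these points give $X_0$ up to $O(2^{-cn})$. If $A$ is large, they can be computed to this accuracy from $(s_1^n,W)$. Hence $H(X^{(n)}\mid s_1^n,W)=o(n)$.

On the other hand $H(X^{(n)}\mid\cP_n)=O(1)$, because $\cP_n$ determines $S_0$, and determines $z_0$ up to $C2^{-cn}$. By conditional independence and \eqref{info},
\begin{align*}
H(X^{(n)}\mid\cF_0)&\le H(X^{(n)}\mid s_1^n)\le I(W;\cP_n\mid s_1^n)+o(n)\\
&\le(j+1)\,I(W_0;\cP_n)+o(n)=o(n).
\end{align*}

{\it Step 2: $X_0$ is $\cF_0$-measurable.} For fixed $M$, the chain rule gives
\[\sum_{k\ge0}I\bigl(s_{-k-M+1}^{-k};X^{(n)}\mid\cF_{-k}\bigr)\le M\,H(X^{(n)}\mid\cF_0)=o(n).\]
So for any $c_5>0$, some term with $k\le c_5n$ is $o(1)$. Pulling a jet back by one step is a Lipschitz operation. Hence $X^{(n)}$ and $\cF_{-k}$ determine $X_{-k}$ up to $C^{k+1}2^{-c_4n}$, which tends to zero if $c_5$ is small.

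By stationarity, there are random variables $Y_n\to X_0$ with $I(s_{-M+1}^0;Y_n\mid\cF_0)\to0$. By Pinsker's inequality and passage to the limit, $X_0$ is conditionally independent of $s_{-M+1}^0$ given $\cF_0$. This holds for every $M$, and $X_0$ is $(\cP_0\vee\cF_0)$-measurable. Thus $X_0$ is $\cF_0$-measurable. Since $j$ was arbitrary, so is the germ of $\gamma_0$ at $z_0$.

{\it Step 3: circles.} By Lemma~\ref{basic}(c) and \eqref{info},
\[H(\omega_{1-n}\cdots\omega_0\mid\cF_0)\ge\delta n-o(n).\]
So two pasts which are conditionally independent given $\cF_0$ have different letters with positive probability. By Step 2 they define the same germ $\gamma_0$. Proposition~\ref{circle} shows that, with positive probability, $\gamma_{-k}$ lies in a circle for all large $k$. By the ergodic theorem, almost surely every $\gamma_n$ lies in a circle.

The map $g=f_{\omega_{-2}\omega_{-1}\omega_0}$ then sends the circle of $\gamma_{-3}$ into that of $\gamma_0$, and it intertwines the two reflections. So the reflection in the circle of $\gamma_0$ permutes the critical values of $g$. By (NR) there are at least three of them. Since there are finitely many maps $g$, only finitely many circles occur. Finally, $z_0\in\gamma_0$ almost surely.
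\end{proof}

\subsection{Proof of Theorem A}
By Lemma~\ref{basic}(c), $\alpha\le h/\chi$. Clearly $\alpha\le2$, and $\alpha\le1$ if $\Pi_*\mu$ is carried by finitely many circles. This proves the theorem when $\delta=0$.

Let $\delta>0$. If $\mu$ is not rectilinear, then $\alpha=2$ by Proposition~\ref{two}, and $\Pi_*\mu$ is not carried by finitely many circles. If $\mu$ is rectilinear, then Proposition~\ref{rect} applies, and $\alpha=1$ by Proposition~\ref{one}. \qed

\subsection{Proof of Theorem B}
Here $p$ is constant. For a branch $\ph$ with word $u$, put $w(\ph)=\prod_ja_{u_j}/d_{u_j}$. Let $W_t$ be the set of branches $\ph$ at centres of cells with $2^{-t-C_1}\le|\ph|\le2^{-t}$, where $C_1$ is a large constant. Let $x_\ph$ be the image of the centre, and put
\[\nu_t=\sum_{\ph\in W_t}w(\ph)\,\delta_{x_\ph}.\]
The branches in $W_t$ have $O(t)$ different lengths, and $\nu$ has full support in $J$. Iterating the equation for $\nu$ therefore gives
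\[\nu(B(x,2^{-t}))\le\nu_t(B(x,C2^{-t})),\qquad\nu_t(B(x,2^{-t}))\le Ct\,\nu(B(x,C2^{-t})).\]
So we may compute $\tau_\nu(q)$ and $D_\infty$ using $\nu_t$ at scale $2^{-t}$.

For each word, a square of side $2^{-t}$ contains $x_\ph$ for only boundedly many $\ph\in W_t$ with that word, as in Lemma~\ref{basic}(c). Since $d_i\ge2$ and these words have length at least $ct$, we get $\nu_t(I)\le C2^{-ct}$. Hence $D_\infty>0$.

{\it The upper bound.} Let $\mu$ be ergodic, and write $\beta=\beta(\mu)$. By Lemma~\ref{basic} and the ergodic theorem, for some $t=\chi n+o(n)$ the set $W_t$ contains $2^{hn-o(n)}$ branches of weight $2^{-\beta n+o(n)}$ whose points $x_\ph$ lie in at most $2^{\alpha\chi n+o(n)}$ squares of side $2^{-t}$. Therefore
\begin{equation}\label{upper}
\tau_\nu(q)\le\frac{q\beta-h}{\chi},\qquad D_\infty\le\frac{\beta-h}{\chi}+\alpha,\qquad h\le\beta.
\end{equation}
The last inequality holds because the weights of the branches of length $n$ at a point sum to one. The bounds $\tau_\nu(q)\le2(q-1)$ and $\tau_\nu(q)\le qD_\infty$ hold for every compactly supported planar probability measure.

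{\it The lower bound.} We argue in the spirit of the relative variational principle of Ledrappier and Walters~\cite{LW}. For any invariant measure $\mu$, put
\[\Delta(\mu)=\lim_{k\to\infty}\frac1kH_\mu(\omega_1\cdots\omega_k\mid z_0).\]
The sequence of entropies is subadditive, so the limit is an infimum. Each entropy is concave and upper semicontinuous as a function of the joint law. It is also affine up to an error of one bit, for mixtures of two laws. Hence $\Delta$ is affine and upper semicontinuous. The same is true of $h$, since the shift on two-sided orbits in $J$ is expansive. For ergodic $\mu$, Lemma~\ref{basic}(c) gives $\Delta\le h-\alpha\chi$.

Let $t\to\infty$ along a sequence realizing $\tau_\nu(q)$. By pigeonholing, there is a family $W\subset W_t$ with a common length $n$, terminal cell and weight $w$, whose points $x_\ph$ lie in $A$ squares, with between $N$ and $2N$ in each, and such that
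\begin{equation}\label{pigeon}
\sum_I\nu_t(I)^q\le t^{O(1)}(AN)\,N^{q-1}w^q.
\end{equation}
Choose $\ph\in W$ uniformly. Let $\omega_1\cdots\omega_n$ be its word and $z_0=x_\ph,z_1,\dots,z_n$ its orbit, extended to an orbit in $J(\tilde f)$. Average the law of this orbit over the times $0\le j<n$. Along a subsequence these averages converge to an invariant measure $\mu$, and
\[t/n\to\chi(\mu),\qquad-n^{-1}\log w\to\beta(\mu).\]
The orbit segments are uniformly separated. So the standard proof of the variational principle~\cite{Wa} gives $\limsup n^{-1}\log(AN)\le h(\mu)$.

We claim that $\limsup n^{-1}\log N\le\Delta(\mu)$. Let $\hat z_j$ be the image of the centre of $[z_0]_t$ under $f_{\omega_1\cdots\omega_j}$. By bounded distortion, $|\hat z_j-z_j|\le C2^{-c(n-j)}$ for $j\le n-C$. Each word occurs boundedly often in each square. So for fixed $k$, the chain rule gives
\[\log N-O(1)\le H(\omega_1\cdots\omega_n\mid[z_0]_t)\le\frac1k\sum_{j=0}^{n-k}H(\omega_{j+1}\cdots\omega_{j+k}\mid\hat z_j)+O(k).\]
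The claim follows from concavity and upper semicontinuity.

Now \eqref{pigeon} yields
\[h(\mu)+(q-1)\Delta(\mu)-q\beta(\mu)+\tau_\nu(q)\chi(\mu)\ge0.\]
The left side is affine and upper semicontinuous in $\mu$, so it attains its maximum at an ergodic measure. For that measure,
\[\tau_\nu(q)\ge q\,\frac{\beta-h}{\chi}+(q-1)\alpha.\]
By Theorem A and the hypothesis on circles, $\alpha$ is $h/\chi$, $2$ or $0$. By the definition of $T(q)$ and \eqref{upper}, the right side is then at least $T(q)$, $2(q-1)$ or $qD_\infty$, respectively. \qed

\end{document}
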